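# The Finiteness Conjecture for transitive pseudo-Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed 3-manifold carries only finitely many transitive pseudo-Anosov flows up to orbit equivalence. This was known for hyperbolic manifolds and, up to finite covers, for graph manifolds. The main new tool is an exact formula for the asymptotic Thurston–Bennequin invariants of the two contact structures of an Anosov flow.

## 1. Introduction

Pseudo-Anosov flows are smooth in the sense of [AT, Definition 5.9] and [CP], and they include Anosov flows. Singular orbits have at least three prongs and may reverse orientation. Smooth models for transitive topological flows are constructed in [Sh, AT].

The *free homotopy data* $\mathcal P(\phi)$ of a flow $\phi$ on $M$ is the set of nontrivial elements of $\pi_1M$ that fix a point of the orbit space. Up to inversion, these are the classes of closed orbits. We call them *periodic*.

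**Theorem A (Finiteness Conjecture).** *A closed connected 3-manifold carries only finitely many transitive pseudo-Anosov flows up to orbit equivalence.*

**Theorem B.** *Let $M$ be a closed connected 3-manifold. As $\phi$ ranges over all pseudo-Anosov flows on $M$, transitive or not, the pair $(\pi_1M,\mathcal P(\phi))$ takes finitely many values up to isomorphism.*

Neither theorem has an orientability hypothesis. For nontransitive flows we do not claim finiteness up to orbit equivalence.

### Previous results

Finiteness for Anosov flows on Seifert and Sol manifolds is classical [Gh, Ba2, Pl]. Barthelmé, Bowden and Mann proved it for Reeb Anosov flows [BM1]. Their approach was extended by Zung [Zu] and Baldwin–Sivek–Zung [BSZ], by Chaidez–Pan to pseudo-Anosov Reeb flows [CP], and by Barthelmé–Tsang–Zung to flows without perfect fits [BTZ]. The strongest previous results are the following.

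- Gabai and Li proved the conjecture for closed hyperbolic manifolds [GL], using Li's finiteness theorem for singular orbits in atoroidal manifolds [Li].
- Bowden and Colin independently proved it on hyperbolic manifolds for Anosov flows, and for flows whose singular orbits have atoroidal complement [BC].
- Barthelmé and Paulet proved finiteness after passing to a finite cover, for graph manifolds and for flows that are skew on every hyperbolic piece [BP].

These papers leave the general toroidal case open, even for Anosov flows.

### Method

An oriented Anosov flow lies in the intersection of a positive and a negative contact structure $\xi_\pm$. Following Bowden and Colin, we study these in the covers with cyclic fundamental group. Each of $\xi_+$ and $\xi_-$ belongs to a finite list up to Dehn twists. The difficulty is that they might be twisted independently.

Theorem 3.1 expresses their invariants through translation lengths in a uniformly Gromov hyperbolic metric on the orbit space. Its proof is inspired by rectangular diagrams of Legendrian links [DP]. In Sections 4 and 5 we show that a large relative twist is either invisible or incompatible with hyperbolicity. Section 6 descends from finite covers. Section 7 controls singular orbits by Sperner's lemma and degree one maps, and then reduces to Anosov flows by the construction of Franks and Williams.

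Besides standard material, we use four theorems.

- **[CGH, Théorème 6].** A closed oriented 3-manifold has finitely many tight contact structures without Giroux torsion, up to diffeomorphism.
- **[BFM].** Only finitely many transitive pseudo-Anosov flows, up to orbit equivalence, have given free homotopy data. Thus Theorem B implies Theorem A.
- **[Liu, Corollary 1.3].** For each $e>0$, a closed oriented 3-manifold has degree $e$ maps to only finitely many 3-manifolds.
- **[BC, Theorem 1.3].** If $P$ is a hyperbolic JSJ piece of a closed 3-manifold, then $\mathcal P(\phi)\cap\pi_1P$ takes finitely many values as $\phi$ ranges over Anosov flows. We use this only for certain peripheral subgroups.

We do not use [GL], [Li] or [BP].

## 2. The orbit space

Call a closed oriented irreducible manifold $W$ *good* if it is hyperbolic, or if it has a nontrivial JSJ decomposition whose pieces are hyperbolic or of the form $\Sigma\times S^1$ with $\chi(\Sigma)<0$. In Sections 2–5, $W$ is good and $G=\pi_1W$. The flow $\phi$ is an *oriented* Anosov flow, meaning that its stable and unstable bundles are oriented.

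The orbit space $\mathcal O$ of the lifted flow is a plane. We draw stable leaves horizontally and unstable leaves vertically, with (east, north, flow) positively oriented. We use the following standard facts [Ba1, Fe1, Fe2, BM2].

**(F1)** A horizontal and a vertical leaf meet at most once. Point stabilizers are trivial or infinite cyclic, and a leaf contains at most one point with nontrivial stabilizer. A nontrivial element is periodic if one of its nontrivial powers fixes a leaf.

**(F2)** A *lozenge* is an open product region bounded by two half-leaves from each of its two corners. It is *positive* if its corners are its southwest and northeast vertices, and *negative* otherwise. A strictly monotone line joining its other two, ideal, vertices is properly embedded and separates the corners. We call this line a *wall* of the lozenge.

The fixed points of a periodic element $\gamma$ are the vertices of a tree $\mathcal T_\gamma$ whose edges are the $\gamma$-invariant lozenges. These are pairwise disjoint, and $\gamma$ fixes no leaf meeting one of them. It translates the orbits over adjacent vertices in opposite directions.

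**(F3)** A *scalloped region* is an open product region that is, in two ways, a bi-infinite line of lozenges with consecutive lozenges sharing a side. An infinite family of pairwise nonseparated leaves lies on a side of a unique scalloped region. The stabilizer of such a region, a *scalloped group*, is isomorphic to $\mathbb Z^2$. It has exactly two periodic directions, one for each line of lozenges. Every $\mathbb Z^2<G$ contains a periodic element. If it contains two independent ones, it lies in a scalloped group.

**(F4)** Let $S(x,y)$ be the ordered set of horizontal leaves that contain $x$ or $y$ or separate them. It is a finite union of closed intervals of the leaf space, and consecutive intervals end in nonseparated leaves. A nonperiodic $g\ne1$ has a nonempty, linearly ordered axis, consisting of the horizontal leaves $\Lambda$ for which $g\Lambda$ separates $\Lambda$ from $g^2\Lambda$.

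Call $g$ a *translation* if the translates $g^j\Lambda$ of some horizontal leaf cut all of $\mathcal O$ into consecutive strips. Then $g$ is not periodic, and $\mathcal O/\langle g\rangle$ is an open annulus.

**Lemma 2.1.** *Every $g\ne1$ is periodic, is a translation, or lies in a scalloped group. The centralizer of a nonperiodic element of a scalloped group is that group.*

*Proof.* Suppose $g$ is not periodic, and take $\Lambda$ on its axis. If the strips do not cover $\mathcal O$, the leaves $g^j\Lambda$ accumulate, at one end, on a $g$-invariant family of nonseparated leaves. This family is infinite by (F1), so (F3) applies.

Conversely, the axis of a nonperiodic element of a scalloped group accumulates on a side of the region. Its centralizer therefore preserves the region. ∎

A *path* is a finite concatenation of horizontal and vertical segments. A *positive run* is a path moving only north and east, or only south and west. A *negative run* moves only north and west, or only south and east. A *cusp* is a point where a path switches between the two kinds of positive run. Write $c(z)$ for the number of cusps of $z$.

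Let $d_+(x,y)$ be the least number of positive runs needed to join $x$ to $y$, and define $d_-$ using negative runs. These are $G$-invariant metrics. Put
$$d=d_++d_-,\qquad \tau_\pm(g)=\lim_{m\to\infty}\frac{d_\pm(x,g^mx)}m,\qquad \tau=\tau_++\tau_-.$$
Leaves and product regions have uniformly bounded diameter. Hence $\tau(g)=0$ unless $g$ is a translation.

**Lemma 2.2.** *The space $(\mathcal O,d)$ is roughly geodesic and Gromov hyperbolic, with universal constants.*

*Proof.* Every path from $x$ to $y$ meets every leaf of $S(x,y)$. Thus
$$d(x,y)\ge d(x,z)+d(z,y)-C$$
for $z$ on such a leaf, with $C$ universal. Sufficiently close leaves are joined by one vertical segment, and nonseparated leaves are joined by three segments. By (F4), we can therefore choose points on successive leaves of $S(x,y)$ with uniformly bounded gaps. The inequality shows that they form a geodesic up to a universal additive error. Triangles of these rough geodesics are thin because $S(x,y)\subset S(x,z)\cup S(z,y)$. ∎

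## 3. The slope formula

The contact structures $\xi_\pm$ of Mitsumatsu and Eliashberg–Thurston contain the flow direction [Mi, ET]. They are universally tight and have no Giroux torsion [BM1, BC]. Projection identifies $(\widetilde W,\xi_+)$ with the space of contact elements of positive slope in $\mathcal O$, and $(\widetilde W,\xi_-)$ with those of negative slope. Along an orbit, the element tends to the horizontal in forward time and to the vertical in backward time.

For $g\ne1$, the cover $W_g=\widetilde W/\langle g\rangle$ is an open solid torus [Si]. A *core* is a knot isotopic to its central circle. A *framing of $g$* is a class of longitudes at infinity. Framings form a $\mathbb Z$-torsor, which we extend to an $\mathbb R$-torsor. A framing $\lambda$ of $g$ lifts to a framing $m\lambda$ of $g^m$.

Two disjoint knots in $W_g$ representing $g$ have a linking number, which is a framing of $g$. To define it, embed $W_g$ as a standard solid torus in $S^3$ with preferred longitude $\lambda$, and add the usual linking number to $\lambda$. In particular, every framed knot representing $g$ determines a framing of $g$. For a Legendrian knot we denote this framing by $tb$.

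Let $t_+(g)$ be the supremum of $tb$ over $\xi_+$-Legendrian cores, and let $t_-(g)$ be the infimum over $\xi_-$-Legendrian cores. Put
$$s_+(g)=\sup_{m\ge1}\frac{t_+(g^m)}m,\qquad s_-(g)=\inf_{m\ge1}\frac{t_-(g^m)}m.$$
If $g$ is periodic, a closed orbit in $W_g$ is a core, since its complement has fundamental group $\mathbb Z^2$. It is Legendrian for both structures, with the same framing. So
$$t_+(g)\ge t_-(g)\quad\text{for periodic }g.\tag{1}$$

If $g$ is a translation, then $W_g=A\times\mathbb R$, where $A=\mathcal O/\langle g\rangle$ and the second factor is the flow direction. Let $\beta(g)$ be the framing given by the annulus $A\times\{0\}$.

**Theorem 3.1.** *If $g$ is a translation, then*
$$s_\pm(g)=\beta(g)\mp\tfrac12\tau_\pm(g)\qquad\text{and}\qquad t_+(g)<t_-(g).$$
*In particular $\tau(g)=2\,(s_-(g)-s_+(g))$.*

### A lemma on tiled discs

Let $D$ be a disc tiled by finitely many unit squares with compatible compass directions. We require four squares at each interior vertex and at most three at each boundary vertex. Developing the tiling gives coordinates $(x,y)$. *Rows* and *columns* are maximal horizontal and vertical edge paths. A vertex is *exposed* if there is no square immediately to its northwest.

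Define a graph $\Gamma(D)\subset\partial(D\times[-1,1])$. It consists of the rows placed on the top face, the columns placed on the bottom face, and the intervals over exposed vertices.

Fix distinct exposed vertices $p,q$. They divide $\partial D$ into a left and a right arc, as seen travelling from $p$ to $q$. Label exposed vertices by $\epsilon=-1$ on the left and $\epsilon=+1$ on the right. The labels of $p$ and $q$ will be chosen below. The *winding* of a path in $\Gamma(D)$ from $p$ to $q$ is
$$\frac14\Big(\sum_{\text{horizontal segments}}\Delta\epsilon-\sum_{\text{vertical segments}}\Delta\epsilon\Big),\tag{2}$$
where $\Delta\epsilon$ is the final value minus the initial value.

**Lemma 3.2.** *The graph $\Gamma(D)$ is a tree. For suitable labels at $p$ and $q$, there is an embedded edge path $z$ in $D$ from $p$ to $q$ such that the path from $p$ to $q$ in $\Gamma(D)$ has winding $-c(z)/2$.*

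*Proof.* If $v$ is not exposed, write $v_W,v_{NW},v_N$ for the other vertices of its northwest square. Using these three vertices, downward induction on $y-x$ shows that the row and column through any vertex lie in one component of $\Gamma(D)$. So $\Gamma(D)$ is connected.

Suppose $D$ has $V$ vertices, $E$ edges and $F$ squares. There are $2V-E$ rows and columns in total, and $V-F$ exposed vertices. Hence $\chi(\Gamma(D))=1$, and $\Gamma(D)$ is a tree.

We can therefore choose numbers $a(\text{row})$ and $b(\text{column})$ with $a+b=\epsilon$ at exposed vertices. Define $\epsilon=a+b$ at all other vertices. Then
$$\epsilon(v)=\epsilon(v_W)+\epsilon(v_N)-\epsilon(v_{NW}).\tag{3}$$
Expression (2) now makes sense for every edge path in $D$. It equals $\frac14\Delta(b-a)$, so it depends only on the endpoints.

Name the corners of a path like those of a rectangle, so that an NE corner has edges going west and south. The cusps of an embedded path are its NE and SW corners. Choose an embedded edge path $z$ from $p$ to $q$ that minimizes the sum of $4^{x-y}$ over its SE, NE and SW corners.

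We claim that all these corners are exposed. If such a corner $v$ is not, reroute $z$ through $v_W,v_{NW},v_N$. The new path either avoids $v$ or passes straight through it. Erase any resulting loops. The corner at $v$ has disappeared, and new corners can occur only at those three vertices. Their total weight is $9/16$ of the weight of $v$, contradicting minimality.

Give a segment of $z$ colour $-1$ if it moves north or east, and colour $+1$ otherwise. Label $p$ and $q$ by the colours of their segments. The label of an exposed corner is the side of $z$ on which its missing northwest square lies. Thus $\epsilon$ equals the colour at the east end of every horizontal segment, and at the south end of every vertical segment.

Next consider an NW corner $v$. Its two segments have the same colour, and their other ends touch the same arc of $\partial D$. Together with part of that arc they enclose a possibly pinched region on their northwest side. This region contains the northwest square of each of its nonexposed vertices. Its exposed vertices all have label equal to that colour. By (3) and induction, $\epsilon(v)$ also equals the colour.

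Consequently $\Delta\epsilon=0$ on every segment, except a horizontal one with a cusp at its west end or a vertical one with a cusp at its north end. In either direction of travel, $\Delta\epsilon=-2$ in the first case and $\Delta\epsilon=+2$ in the second. Each cusp occurs exactly once in this way, so (2) equals $-c(z)/2$. ∎

### Proof of Theorem 3.1

We treat $\xi_+$. The case of $\xi_-$ is its mirror image.

Tilt finitely many horizontal and vertical segments in $A$ slightly, so that they have positive slope. Their Legendrian lifts lie very high and very low respectively in $A\times\mathbb R$. Joining them by flow segments gives a Legendrian graph whose contact framing is the northwest direction. For an essential embedded closed path $z$, this gives a core with $tb=\beta(g)-c(z)/2$, by the usual formula for fronts.

**Lower bound.** Let $\Lambda$ be a leaf as in the definition of a translation, and let $x\in\Lambda$. Take a path realizing $d_+(x,g^mx)$ and erase its loops. Choose a subpath crossing the strip between $\Lambda$ and $g^m\Lambda$, and close it up along $g^m\Lambda$. This is an embedded closed path in $\mathcal O/\langle g^m\rangle$ with at most $d_+(x,g^mx)+O(1)$ cusps. Hence $s_+(g)\ge\beta(g)-\tau_+(g)/2$.

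**Upper bound.** Let $K$ be a Legendrian core. Choose a compact essential annulus $B\subset A$, bounded by paths and meeting $\Lambda$ in one spanning segment $e$. Take $B$ and $R$ large enough that $K$ lies inside the solid torus $V=B\times[-R,R]$.

By (F1) and Poincaré–Bendixson, no half-leaf stays in $B$. So $e$ and the leaves through the corners of $\partial B$ tile $B$ by finitely many rectangles. Define $\Gamma(B)\subset\partial V$ as for discs.

After an isotopy supported away from $K$, this graph is Legendrian. Pushing it northwest while expanding the flow coordinate moves it off $V$. Therefore *its contact framing agrees with the framing given by $\partial V$*.

Let $D_m\subset\widetilde B$ be the disc between $e$ and $g^me$. Apply Lemma 3.2, with $p,q$ the west ends of these segments, to obtain a path $z_m$. A horizontal segment passing over the centre line of $D_m$ from left to right is a positive crossing, and a vertical segment passing under it from left to right is a negative one. So (2) counts turns around the centre line. All errors below are bounded independently of $m$.

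Delete from the path in $\Gamma(D_m)$ the part lying over $e\cup g^me$. Boundedly many disjoint arcs remain on the cylinder $\partial\widetilde V$, and they lie in the lift of $\Gamma(B)$. Arcs with both endpoints at the same end have bounded winding. Arcs crossing the cylinder alternate in direction, and have the same winding up to a bounded error when oriented alike. Thus some crossing arc has winding $-c(z_m)/2+O(1)$.

Close this arc in the $(m+1)$-fold cover of $\partial V$. For the extra fundamental domain, use a Legendrian approximation of one of finitely many fixed arcs. We obtain a Legendrian longitude $K'$ of slope
$$\lambda=(m+1)\beta(g)-\tfrac12c(z_m)+O(1),\qquad\text{with}\qquad tb(K')=\lambda+O(1).$$
The lift of $K$ and $K'$ cobound an embedded annulus inducing the framing $\lambda$. The Bennequin–Eliashberg inequality [El] gives
$$\big((m+1)\,tb(K)-\lambda\big)+\big(tb(K')-\lambda\big)\le0.$$
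Hence
$$(m+1)\big(\beta(g)-tb(K)\big)\ge\tfrac12c(z_m)-O(1).\tag{4}$$
Since $c(z_m)\ge m\tau_+(g)-1$, we get $tb(K)\le\beta(g)-\tau_+(g)/2$. Applying this to the powers of $g$ proves the formula.

**Strictness.** We have $t_+(g)\le\beta(g)\le t_-(g)$. Suppose both are equalities, and use the same $B$ for two cores attaining them. By (4), $c(z_m)$ is bounded. So $B$ contains arbitrarily long positive runs, and hence a closed one. Likewise it contains a closed negative run.

The element $g$ translates the tiling coordinates of $\widetilde B$ by some vector $(\alpha_1,\alpha_2)$. The two runs give $\alpha_1\alpha_2\ge0$ and $\alpha_1\alpha_2\le0$. Thus the closed positive run is purely horizontal or purely vertical. It is then a closed leaf, contrary to (F1). ∎

## 4. Tori

Two functions such as $t_+$ are *equivalent* if, for each $g$, they agree on $g^m$ for all sufficiently large $m$. Write $[t]$ for the equivalence class. It determines $s$, because cores lift to cores. Orientation-preserving diffeomorphisms of $W$ act on these classes.

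Let $T$ be an embedded incompressible torus with group $Z$. The corresponding cover $W_Z$ is $T\times\mathbb R$ [Si]. Each nontrivial $k\in Z$ has a *torus framing* $\theta(k)$. If $k'\in Z$ is independent of $k$ and $K\subset W_k$ represents $k$, then
$$\theta(k)=\operatorname{lk}(K,k'^NK)\quad\text{for large }N.\tag{5}$$
Put
$$\ell_+(k)=\theta(k)-s_+(k),\qquad \ell_-(k)=s_-(k)-\theta(k).$$
If $K$ is a closed orbit, its stable leaf is a properly embedded annulus missing $k'^NK$. By (5), its contact framings equal $\theta(k)$. Thus
$$\ell_\pm(k)\le0\quad\text{for periodic }k\in Z.\tag{6}$$

### Dehn twists

For $\eta\in Z$, let $D_\eta$ be the Dehn twist along $T$ in direction $\eta$.

**Lemma 4.1.** *Fix a sign, and drop it from the notation. At least one of the following holds.*

*(L) Every Dehn twist along $T$ preserves $[t]$.*

*(R) There is a primitive periodic $\gamma\in Z$ such that $D_\gamma$ preserves $[t]$, and $\ell(k)>0$ for all $k\in Z\setminus\langle\gamma\rangle$.*

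*In particular, (L) holds if $\ell\le0$ on two independent elements.*

*Proof.* We first show that if $W_Z$ contains an incompressible convex torus with dividing slope $\eta$, then $D_\eta$ preserves $[t]$.

In standard form, the torus has a neighbourhood with contact form $\cos(2\pi nx)\,dz+\sin(2\pi nx)\,dy$, where $y$ is the direction $\eta$. Pull this form back by a twist $y\mapsto y+\rho(z)$. The linear interpolation between the two forms consists of contact forms. By Gray's theorem, the twist of $W_Z$ is isotopic to a contactomorphism, through an isotopy supported in a compact region $T\times J$.

Now consider the Bass–Serre tree of $T\subset W$. If $g$ is elliptic, it is represented by a framed loop away from the support of $D_\eta$, and there is nothing to prove.

Otherwise put $h=g^m$ with $m$ large, and suppose the axis of $h$ crosses $\widetilde T$. The $h$-translates of the slab $\widetilde T\times J$ are disjoint, because many lifts of $T$ separate $\widetilde T$ from $h\widetilde T$. Lift the twist of $W_Z$ to $\widetilde W$ so that it is the identity behind the slab and the deck transformation $\eta^{\pm1}$ ahead of it. It carries a fundamental domain for $h$ to one for $h'=\eta^{\pm1}h$. The induced diffeomorphism $W_h\to W_{h'}$ is isotopic to a contactomorphism, so it takes $t(h)$ to $t(h')$.

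Represent $h$ by a framed loop crossing $T$ minimally. This operation twists the loop at one crossing and preserves its translation length in the tree. Perform it at each crossing in turn. The result is the image of the framed loop under $D_\eta$. This proves the claim.

If two different dividing slopes occur in $W_Z$, then two different slopes occur on disjoint tori, by comparison with a distant torus. All slopes in an interval then occur [Gi, Ho]. These include a basis of $Z$, so (L) holds.

Suppose only one slope $\gamma$ occurs. Every compact subset of $W_Z$ lies in a nonrotative $T^2\times I$ with convex boundary. Such a layer is classified by the dividing arcs on an annulus transverse to $\gamma$, at least two of which cross the annulus [Ho, §5]. Joining arcs in added collars reduces them to exactly two crossing arcs. Thus the layer embeds, parallel to $z=0$, in
$$\big(T^3,\ \cos(2\pi x)\,dz+\sin(2\pi x)\,dy\big),$$
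with $\gamma$ the $y$-direction.

A core of $W_{k^m}$ therefore embeds in a finite cover of this $T^3$ as a knot isotopic to a linear curve. Kanda's inequality [Ka] bounds its twisting relative to the linear framing by $-m|k\cdot\gamma|$. Hence $\ell(k)\ge|k\cdot\gamma|$. Finally, $\gamma$ is periodic by (F3) and (6). ∎

### Chains of lozenges

Let $\gamma\in Z$ be periodic, and let $k\in Z$ be independent of $\gamma$. By (F1), $k$ translates along a line $\mathcal C$ in $\mathcal T_\gamma$, which we call the *chain*. A vertex of $\mathcal C$ is *straight* if its two lozenges have the same sign. Otherwise they share a side. Let $N_\pm$ be the number of straight vertices of each sign per period of $k$.

Each positive lozenge is traversed by $\mathcal C$ towards the northeast or towards the southwest. Suppose two successive positive lozenges $P,P'$ have $j\ge0$ negative lozenges between them. Define $\iota\in\{0,1\}$ by requiring that $j-1+\iota$ be even exactly when $P$ and $P'$ have the same direction. In particular $\iota=1$ when $j=0$.

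Let $I_+$ be the sum of $\iota$ over one period, with $I_+=0$ if there are no positive lozenges. Define $I_-$ symmetrically. Then $I_\pm\ge N_\pm$.

**Lemma 4.2.** *If $k$ is a translation, then $2\ell_\pm(k)=I_\pm$ and $\tau(k)=I_++I_-$.*

*Proof.* We first prove
$$\tau_+(k)=N_--N_++I_+.\tag{7}$$
A path between distant vertices of $\mathcal C$ meets the intervening walls, and the first meetings occur in order. When it first meets the wall of a positive lozenge, it is moving in that lozenge's direction.

No positive run meets two consecutive negative lozenges, since they lie northwest and southeast of their common corner. So between the walls of $P$ and $P'$ the path has at least $j-1$ cusps. By parity it has at least $j-1+\iota$.

This number can be achieved from any point of $P$. If $j=0$, cross a leaf of the common corner and turn immediately into $P'$, with no cusp. If $j\ge1$, follow a leaf in the direction of $P$ across the first negative lozenge. Just after crossing a leaf of the next corner, turn and cross the next negative lozenge, and continue. This uses $j-1$ cusps. At most one more is needed to enter $P'$ in its direction.

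Summing $j-1+\iota$ gives (7). If all lozenges are negative, the same argument gives one cusp per lozenge, and (7) again holds.

Next take a $k$-invariant line $z$ through the vertices of $\mathcal C$ that crosses each lozenge strictly monotonically. Lift it to a knot $K\subset W_k$. The lines $z$ and $\gamma^Nz$ meet only at the vertices. At each vertex, the upper strand is the one closer to the horizontal leaf, because a deck transformation that moves an orbit forward expands its stable leaf in $\mathcal O$.

A straight vertex thus gives a crossing with the sign of its lozenges. At other vertices the two lines touch without crossing. By (5),
$$\theta(k)-\beta(k)=\tfrac12(N_+-N_-).$$
Together with (7) and Theorem 3.1, this gives $2\ell_+(k)=I_+$. The other sign is symmetric. ∎

We use two results of Barbot and Fenley [Ba1, BaF].

**(F5)** If $Z$ is not scalloped, no $G$-translate of a vertex of its chain lies in a lozenge of the chain. This expresses the fact that $T$ is homotopic to a weakly embedded union of Birkhoff annuli.

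**(F6)** Suppose the fibre $h$ of a piece $Q=\Sigma\times S^1$ is periodic. The quotient of the minimal $\pi_1\Sigma$-invariant subtree of $\mathcal T_h$ is a finite ribbon graph, and it is a spine of $\Sigma$. Its cyclic order at a vertex is the order in $\mathcal O$ or the reverse, according to the direction in which $h$ translates the orbit.

Call such a piece *periodic*, and call other Seifert pieces *free*. At each vertex of the spine, add a leg to $\partial\Sigma$ for every quadrant not occupied by an edge. The edges and legs in northwest and southeast quadrants form an embedded 1-manifold $C_+\subset\Sigma$. The others form $C_-$.

The cyclic order reverses along every edge, by (F2). So $\iota=1$ precisely when the chain enters and leaves a strand of $C_+$ on opposite sides. If $k$ projects to an essential simple closed curve $c\subset\Sigma$, it follows that
$$I_\pm=i(c,C_\pm),\tag{8}$$
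where $i$ is geometric intersection number. Both numbers vanish exactly when the chain is a line of side-sharing lozenges as in (F3). Such a chain always turns the same way in the spine, so $c$ is then peripheral.

**Lemma 4.3.** *A scalloped group is conjugate to the group of a JSJ torus. Any adjacent Seifert piece is periodic.*

*Proof.* The group is conjugate into a piece, and by Lemma 2.1 it is the centralizer of each of its nonperiodic elements. In a hyperbolic piece it is therefore a peripheral group. In a Seifert piece it contains the fibre. The fibre has nonabelian centralizer, so it is periodic. The chain is then a line of lozenges, hence peripheral. ∎

**Lemma 4.4.** *Let $T$ be a JSJ torus, and let $k\in Z$ be a translation with $\ell_+(k)>0$ and $\ell_-(k)>0$. Let $u\notin Z$ belong to the group of an adjacent piece. Then $k$ and $uku^{-1}$ have no common fixed point at infinity in $(\mathcal O,d)$.*

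*Proof.* Since $\tau(k)>0$, the group $Z$ is not scalloped, and $\mathcal C$ and $\mathcal C'=u\mathcal C$ are quasi-axes. Suppose they have rays at bounded distance.

A wall has bounded diameter and meets every path between points that it separates. So it cannot separate two points that are close to each other and far from it. It follows that every wall far along the ray of $\mathcal C$ separates two vertices of $\mathcal C'$.

First suppose the chains have a common vertex. Then $\gamma$ and $u\gamma u^{-1}$ have a common power, so the piece is Seifert with $\gamma$ in the fibre direction. Both chains are lines in $\mathcal T_\gamma$, and the separation property forces them to share a ray. This is impossible for distinct boundary lines in the universal cover of the spine.

So they have no common vertex. By (F1) and (F5), no vertex of either chain lies in a closed lozenge of the other. Two intersecting lozenges $L\subset\mathcal C$ and $L'\subset\mathcal C'$ must therefore cross: $L'$ meets both vertical sides of $L$, or both horizontal sides. We say that $L$ has *horizontal* or *vertical* type, respectively. Every lozenge far along the ray has a type. The type is unique because the lozenges of $\mathcal C'$ are disjoint.

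We make three observations about these lozenges.

1. *Two lozenges of vertical type cannot have horizontal sides on distinct nonseparated leaves.* Otherwise the two crossing lozenges of $\mathcal C'$ meet a common horizontal leaf. Their intervals of horizontal leaves then coincide, since $u\gamma u^{-1}$ preserves each interval and has no fixed point in it. A vertical leaf would thus meet both nonseparated leaves, which is impossible. The same holds with the two directions exchanged.

2. *Two lozenges sharing a vertical side both have horizontal type*, and symmetrically. If one has horizontal type, so does the other. They cannot both have vertical type, by observation 1 applied to their outer corners.

3. *The type changes at a straight vertex.* The chain $\mathcal C'$ passes from one lozenge to the next through one of the two remaining quadrants. So it meets a horizontal side of one and a vertical side of the other.

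Cut $\mathcal C$ at its straight vertices. By observation 2, each resulting block is a line of lozenges crossed by a single leaf, say a horizontal one. If a block had even length, the horizontal leaves of its end vertices would be nonseparated. This contradicts observations 1 and 3. Signs alternate within a block, so all straight vertices have the same sign. Thus $N_+N_-=0$.

There is also a path along $\mathcal C$ that crosses each block in one leaf and turns once at each straight vertex. Each turn starts a new run for exactly one of the two signs. Hence
$$I_++I_-=\tau(k)\le N_++N_-.$$
Since $I_\pm\ge N_\pm$, we get $I_\pm=N_\pm$. So one of $\ell_\pm(k)$ vanishes, a contradiction. ∎

## 5. Finiteness on good manifolds

Let $\mathcal D$ be the subgroup of the mapping class group generated by Dehn twists along incompressible tori. It has finite index in $\operatorname{Out}(G)$, by Johannson [Jo] or Mostow rigidity.

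The group $\mathcal D$ is a product of commuting subgroups. These are the group of twists along JSJ tori and, for each Seifert piece $Q=\Sigma\times S^1$, the group $\mathcal D_Q$ of twists along vertical tori. The latter maps onto the pure mapping class group $\operatorname{PMod}(\Sigma)$, with boundary components treated as punctures. The kernel is abelian and finitely generated, by JSJ twists and *fibre twists*, meaning twists in the fibre direction.

**Theorem 5.1.** *The pairs $(\mathcal P,\tau)$ of oriented Anosov flows on a good manifold form finitely many $\mathcal D$-orbits.*

*Proof.* Let $\phi_i$ be a sequence of such flows. We freely pass to subsequences and replace flows by their images under $\mathcal D$. Symbols without an index refer to the first flow of the current sequence.

By [CGH], we may assume
$$[t^i_+]=[t_+],\qquad [t^i_-]=f_i[t_-],\qquad f_i\in\mathcal D.$$
Let $S_\pm$ be the stabilizers of $[t_\pm]$ in $\mathcal D$. We may multiply $f_i$ on the left by $S_+$ and on the right by $S_-$. We remove its commuting factors one at a time. A factor independent of $i$ disappears when we take a new first flow as reference.

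**Step 1: free pieces.** Let $Q$ be free, with fibre $h$. By Lemma 2.1, $h$ is a translation. It is central in $\pi_1Q$, so Lemma 4.4 gives $\ell_+(h)\le0$ or $\ell_-(h)\le0$. Here the torus framing of $h$ is the product framing, for every vertical torus.

Each vertical torus contains a periodic element independent of $h$. By (6) and Lemma 4.1,
$$\mathcal D_Q\subset S_+\quad\text{or}\quad\mathcal D_Q\subset S_-.\tag{9}$$
This removes the $Q$-factor.

**Step 2: periodic pieces.** Let $Q=\Sigma\times S^1$ be periodic. If $\Sigma$ is a pair of pants, $\mathcal D_Q$ consists of JSJ twists, so assume it is not. Each $f_i$ preserves the fibre and its product framing. By (1), Theorem 3.1 and Lemma 2.1, the piece is periodic for every $\phi_i$.

Let $\bar f_i\in\operatorname{PMod}(\Sigma)$ be induced by $f_i$. For nonperipheral simple closed curves $c$, Lemmas 4.2 and 4.3 and equation (8) give
$$i(c,C^i_+)=i(c,C_+),\qquad i(c,C^i_-)=i(c,\bar f_iC_-).\tag{10}$$
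For a peripheral curve, $i(c,C^i_\pm)$ is also bounded independently of $i$. It is zero if the torus is scalloped, and otherwise it is given by Lemma 4.2.

Erase the bivalent vertices of the spine of $\phi_i$. Up to $\operatorname{PMod}(\Sigma)$, there are finitely many resulting spines. Each of their edges is traversed by a boundary curve, so boundedly many of the crossings counted in (8) occur entirely within that edge. Every other crossing involves a branch vertex.

Consequently there are $m_i\in\operatorname{PMod}(\Sigma)$ such that $i(m_ic,C^i_\pm)$ is bounded for each fixed $c$. Apply this and (10) to a finite filling family of curves. After discarding inessential and peripheral components, the systems $m_i^{-1}C_+$ and $m_i^{-1}\bar f_iC_-$ lie in finitely many isotopy classes. So the $\bar f_i$ lie in finitely many double cosets
$$\operatorname{Stab}(C_+)\,\bar f\,\operatorname{Stab}(C_-).$$

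A finite index subgroup of $\operatorname{Stab}(C_\pm)$ is generated by twists along curves $c$ with $i(c,C_\pm)=0$. By Lemmas 4.1 and 4.2, these twists lift to $S_\pm$. Fibre twists lie in both $S_+$ and $S_-$, by (6) and Lemma 4.1. This removes the $Q$-factor, up to JSJ twists.

**Step 3: JSJ tori.** Now $f_i$ is a product of JSJ twists. Fix a JSJ torus $T$. If (L) holds for either sign, we can remove its twists. Otherwise (R) holds for both signs, with the same $\gamma$ by (6).

Complete $\gamma$ to a basis $\gamma,\mu$ of $Z$. After removing powers of $D_\gamma$, the $T$-factor is $D_\mu^{a_i}$. We show that $a_i$ is bounded. Since $\ell^i_\pm=\ell_\pm$ is positive on $Z\setminus\langle\gamma\rangle$, the group $Z$ is not scalloped for any $\phi_i$. So $\mu$ is a translation for every $\phi_i$, and $\tau^i(\mu)=\tau(\mu)>0$.

Choose $u,v\notin Z$ in the groups of the pieces on the two sides of a lift of $T$. Represent $uv$ by a framed loop that crosses $T$ twice and avoids the other JSJ tori. Its image under $D_\mu^b$ represents
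$$g_b=u\mu^bv\mu^{-b}$$
and gives a framing $\lambda_b$ of $g_b$. Put $F_\pm(b)=s_\pm(g_b)-\lambda_b$. We claim that
$$F_\pm(b)=\mp2|b|\,\ell_\pm(\mu)+o(|b|).\tag{11}$$

The lifted loop is isotopic to a curve made of two fixed arcs and two long arcs. Each long arc runs for $|b|$ periods along a fixed $\mu$-curve in a lift of $T$, with the torus framing. By Lemma 4.4, successive long arcs have bounded Gromov products in $(\mathcal O,d)$. For large $|b|$, the projected curve is therefore a uniform quasigeodesic, and
$$\tau(g_b)=2|b|\,\tau(\mu)+O(1).$$
In particular $g_b$ is a translation. The triangle inequality gives $\tau_\pm(g_b)\le2|b|\tau_\pm(\mu)+o(|b|)$. Their sum is sharp, so each is an equality up to $o(|b|)$.

For a framed knot with generic projection, its framing minus $\beta$ is its writhe plus its twisting relative to the flow direction. Our quasigeodesic crosses itself only at parameter values a bounded distance apart. Apart from bounded contributions near the junctions, both writhe and twisting therefore come from the $2|b|$ periods of the $\mu$-curve. Thus
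$$\lambda_b-\beta(g_b)=2|b|\big(\theta(\mu)-\beta(\mu)\big)+O(1).$$
Theorem 3.1 now gives (11).

Twists along other JSJ tori fix these framed loops. So there are $b_0,\varepsilon>0$ such that
$$s^i_-(g_b)-s^i_+(g_b)=F_-(b-a_i)-F_+(b)\ge\varepsilon|a_i|\tag{12}$$
whenever $|b|\ge b_0$ and $|b-a_i|\ge b_0$.

We now bound the left side from above, using the orbit space $(\mathcal O_i,d_i)$. If $w$ belongs to the group of a piece, then $s^i_\pm(w)=s_\pm(w)$. By Theorem 3.1, $\tau^i(w)$ is bounded in $i$.

In a Gromov hyperbolic space, bounds on the translation lengths of two isometries and their product give a point moved a bounded distance by both [BrF]. The spaces $\mathcal O_i$ are uniformly hyperbolic by Lemma 2.2. So there are points $x_i$ moved a bounded distance by $u$ and $\mu$, and points $y_i$ moved a bounded distance by $v$ and $\mu$.

Since $\tau^i(\mu)$ is a fixed positive number, the $\mu$-orbits of $x_i$ and $y_i$ are uniform quasigeodesics with the same endpoints. Hence $d_i(x_i,\mu^{b_i}y_i)$ is bounded for some integers $b_i$. Changing $b_i$ by a bounded amount, we may also assume $|b_i|\ge b_0$ and $|b_i-a_i|\ge b_0$. Then $g_{b_i}$ moves $x_i$ a bounded distance.

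The element $g_{b_i}$ is hyperbolic on the JSJ tree. By Lemmas 2.1 and 4.3, it is periodic or a translation for $\phi_i$. By (1) or Theorem 3.1, the left side of (12) is bounded above at $b=b_i$. Therefore $a_i$ is bounded.

**Step 4: conclusion.** We may now assume that $[t^i_+]$ and $[t^i_-]$ are constant, and that the same JSJ tori are scalloped for all $i$.

Let $g$ lie outside the scalloped groups. By (1) and Theorem 3.1, it is periodic exactly when $t_+(g^m)\ge t_-(g^m)$ for all large $m$. If it is not periodic, then $\tau(g)=2(s_-(g)-s_+(g))$. So $\mathcal P$ and $\tau$ are constant outside the scalloped groups.

On a scalloped group, $\tau$ vanishes. If its torus lies between two Seifert pieces, its periodic directions are the two fibres, by Lemma 4.3. Otherwise it borders a hyperbolic piece, and [BC, Theorem 1.3] leaves finitely many possibilities for its periodic elements. Thus $(\mathcal P,\tau)$ is constant on a subsequence. ∎

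## 6. Descent from finite covers

**Proposition 6.1.** *For an oriented Anosov flow on a good manifold, the stabilizer $S$ of $(\mathcal P,\tau)$ in $\operatorname{Out}(G)$ has finitely many conjugacy classes of finite subgroups.*

*Proof.* For a periodic piece, the image of $S\cap\mathcal D$ in $\operatorname{PMod}(\Sigma)$ preserves the function $i(\cdot,C_+)+i(\cdot,C_-)$ on nonperipheral curves. Testing on a filling family shows that the essential parts of $C_\pm$ have finite orbits. Together they fill $\Sigma$, by the remark after (8). So this image is finite.

For a free piece $Q$, we claim that $S\cap\mathcal D_Q$ has finite index image in $\operatorname{PMod}(\Sigma)$. Elements of $\mathcal D_Q$ act trivially on the JSJ torus groups. By Step 4, those preserving both $[t_\pm]$ lie in $S$. By Step 1, we may assume that $\mathcal D_Q$ preserves $[t_-]$ and that $\ell_+(h)>0$ for the fibre $h$. Every $\xi_+$-Legendrian knot isotopic to a fibre then has negative twisting.

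Make $\partial Q$ convex. Its dividing curves are not fibres, so we may take fibres as Legendrian rulings. Fix arcs cutting $\Sigma$ into a disc. For $f\in\mathcal D_Q$, isotope $f_*\xi_+$ relative to $\partial Q$ so that the vertical annuli over these arcs are convex.

Their dividing sets have a fixed number of endpoints. They have no closed components: tightness excludes contractible ones, and an essential one would give a fibre with twisting zero. So there are finitely many dividing sets up to Dehn twists of the annuli. These twists are realized independently by the fibre twists, which form the group $H^1(\Sigma,\partial\Sigma;\mathbb Z)$.

Cutting along the annuli leaves a solid torus, which has finitely many tight structures with given convex boundary [Gi, Ho]. Thus the $\mathcal D_Q$-orbit of $\xi_+$ is finite modulo isotopy and fibre twists. This proves the claim.

Now map $S$ to the extended mapping class group of the disjoint union of the bases of the free pieces. The image has finite index. The kernel is finitely generated and virtually abelian.

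By Nielsen realization [Ke], the target has finitely many conjugacy classes of finite subgroups, and so does any finite index subgroup. The preimage in $S$ of each finite subgroup is finitely generated and virtually abelian. It too has finitely many conjugacy classes of finite subgroups. The proposition follows. ∎

**Theorem 6.2.** *Fix a closed connected orientable 3-manifold $W_0$. Consider all Anosov flows $\phi$ on connected manifolds $W$ such that $W=W_0$ or $W_0$ double covers $W$. They give finitely many pairs $(\pi_1W,\mathcal P(\phi))$ up to isomorphism.*

*Proof.* We may assume that $W_0$ is aspherical. The Seifert and Sol cases follow from the classical classification [Gh, Ba2, Pl].

Otherwise $W_0$ has a good finite cover [AFW], and finite covers of good manifolds are good. Choose a good cover whose group $G$ is characteristic in $\pi_1W_0$ and maps trivially to $H_1(W_0;\mathbb Z/2)$. Every flow under consideration lifts to an orientable flow on this cover. By Theorem 5.1, we may fix its pair $(\mathcal P,\tau)$.

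The group $\pi_1W$ is an extension of a finite group $F$ of bounded order by $G$. Since $G$ has trivial centre, the extension is determined by the homomorphism $F\to\operatorname{Out}(G)$. Its image lies in $S$, because changing orientations at most exchanges $d_+$ and $d_-$. By Proposition 6.1, there are finitely many such homomorphisms up to conjugation in $S$.

Finally, $\mathcal P(\phi)$ consists of the elements having a power in $\mathcal P$. ∎

This proves Theorem B for Anosov flows.

## 7. Singular orbits

Fix a closed connected manifold $M$, and let $\phi$ be a pseudo-Anosov flow on it with singular orbits. The stable leaf of a singular point $p\in\mathcal O$ consists of $n\ge3$ *prongs*, which cut $\mathcal O$ into $n$ *sectors*. Distinct singular points have disjoint stable leaves. A nonsingular vertical segment meets each stable leaf at most once.

We will use the following observation.

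> (∗) A compact subset of $\mathcal O$ meets two prongs of $p$ for only finitely many $p$.

It suffices to consider two vertical segments $I,J$. Suppose they meet different prongs of each of $p_1,p_2,p_3$, whose leaves occur in this order along $I$. The leaves of $p_1$ and $p_3$ lie in the two sectors of $p_2$ adjacent to the prong met by $I$. The segment $J$ meets both sectors, so it crosses that same prong. This contradiction proves (∗).

### Bounding the singular link

**Lemma 7.1.** *The numbers of singular orbits and prongs are bounded in terms of $M$. There is an orientable finite cover $M_1$, depending only on $M$, in which the stabilizer of each singular point fixes all its sectors.*

*Proof.* Fix a triangulation of $M$ with $f$ triangles. Perturb it so that its vertices avoid singular stable leaves. Say that $p$ *splits* a lifted triangle if the vertices project to three different sectors of $p$. At most one singular point splits a given triangle. Indeed, for $q\ne p$, all but one of the sectors of $p$ lie in a single sector of $q$.

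Let $g$ generate the stabilizer of $p$, and let $r>0$ be least such that $g^r$ fixes all sectors. Give two adjacent sectors colours 1 and 2, and give the others colour 3. This colours the vertices of the open solid torus $\widetilde M/\langle g^r\rangle$.

Each triangle of $M$ has at most six three-coloured lifts there. This is because its lifts split by $p$ form at most one $\langle g\rangle$-orbit, and $\langle g\rangle/\langle g^r\rangle$ acts freely on ordered pairs of adjacent sectors. A tetrahedron has zero or two three-coloured faces. So these faces are dual to closed curves of total length at most $6f$.

By (∗), all but finitely many simplices of the solid torus meet at most one prong of $p$. The colours therefore wind once around a large meridian. By Sperner's lemma, one of the dual curves is essential. Hence $g^{rj}$, for some $j\ne0$, belongs to a finite set $\mathcal K$ of nontrivial conjugacy classes depending only on the triangulation.

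A nontrivial element of $\pi_1M$ has roots of only finitely many orders [AFW]. So $r$ is bounded by some $r_0$. Every adjacent pair of sectors occurs in a split triangle. Thus there are at most $f$ singular orbits, each with at most $6fr_0$ prongs.

Cyclic subgroups of $\pi_1M$ are separable [Ha, AFW]. There is therefore a finite quotient in which every element of $\mathcal K$ has order divisible by $r_0!$. The order of $g$ in this quotient is divisible by $r$. Take an orientable finite cover of the corresponding cover. ∎

Let $N_1$ be the exterior of the singular orbits in $M_1$. Each boundary torus has a basis consisting of a meridian and a longitude along a prong.

**Lemma 7.2.** *There is a degree one map of pairs $(X,\partial X)\to(N_1,\partial N_1)$, where $X$ belongs to a finite list depending only on $M$. In fixed bases for $\partial X$ and the above bases for $\partial N_1$, the boundary maps have bounded matrices.*

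*Proof.* Fix a triangulation of $M_1$, perturbed as before. For every singular point and every unordered pair of its sectors, choose a shortest way around the point between them. This specifies at most $n/2$ prongs. By Lemma 7.1, the choices can be made equivariantly under $\pi_1M_1$.

Consider paths that avoid singular points and whose endpoints avoid singular stable leaves. Call such a path *efficient at $p$* if it meets at most one prong of $p$, or if its endpoints lie in different sectors and it meets only the chosen prongs.

Any two such endpoints are joined by a path efficient at every singular point. To see this, start with any path. By (∗), it fails at finitely many points. If it fails at $p$, replace the part between its first and last meetings with the leaf of $p$. The new part runs in a thin neighbourhood $U$ of a compact piece of that leaf, and crosses only the chosen prongs, or no prong if the endpoints lie in one sector.

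This creates no new failure if $U$ is thin enough. Indeed, apply (∗) to the union of the old path and a fixed such neighbourhood. Then shrink $U$ to miss the leaves of the resulting finitely many points $q\ne p$. Induction gives the required path.

Choose efficient paths equivariantly for all edges. Lifting them along the flow gives a map from the 1-skeleton to $N_1$, homotopic in $M_1$ to the inclusion. We extend it using the following fact. If a finite connected planar graph misses a prong of $p$, then $p$ lies in its unbounded complementary region, and so does not obstruct contracting its loops.

*Triangles.* If $p$ does not split a triangle, the boundary of the triangle meets at most $\lfloor n/2\rfloor+1<n$ prongs of $p$. So this boundary lies in a disc containing at most one singular point, namely the one that splits it. Its winding number around that point is $0$ or $\pm1$, because each edge crosses a net number of at most $n/2$ prongs. Puncture the triangle if the winding number is nonzero. The map extends over the punctured 2-skeleton.

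*Tetrahedra.* For each singular point, the winding numbers of the four faces sum to zero. So a tetrahedron has zero, two or four punctured faces. If there are two, join the punctures by an unknotted arc. If there are four, there are two cases.

- The vertices lie in four different sectors of some $p$. Every other singular point then has at least three vertices in one sector, and the 1-skeleton misses one of its prongs. So the 1-skeleton lies in a disc containing only $p$. Pair punctures of opposite signs by two standard unlinked arcs.

- Otherwise, name the vertices $a,b,c,e$ so that a point $p$ separates them as $a\mid b\mid ce$. The point $q$ splitting $ace$ separates them as $ab\mid c\mid e$. The quadrilateral $acbe$ misses a prong of $p$, since two shortest ways from one sector to two different sectors cannot use all prongs. The same holds for $q$. Any other singular point has three vertices in one sector, or separates them as $ab\mid ce$, and again a prong is missed. So the quadrilateral is null-homotopic. Join the punctures by two standard arcs separated by a disc that it bounds.

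The arcs form a link from a finite list. Let $X$ be its exterior. We have constructed a homomorphism $\pi_1X\to\pi_1N_1$ that takes meridians to meridians and induces the identity on $\pi_1M_1$.

The kernel of $\pi_1N_1\to\pi_1M_1$ is free on meridians of the singular points of $\mathcal O$. It follows that the centralizer of a meridian is its peripheral subgroup. Our homomorphism therefore respects peripheral subgroups. Since $N_1$ is aspherical, it is induced by a map of pairs. Filling in the solid tori gives a self-map of the aspherical manifold $M_1$ inducing the identity on $\pi_1$. So the degree is one.

Finally, suppose a fixed longitude of $X$ maps to $j$ longitudes plus $k$ meridians. The integer $j$ is bounded, because a fixed nontrivial element has roots of bounded order. Represent the longitude by an edge loop of length $L$. A suitable lift of its image crosses a net number $kn$ of prongs of the corresponding singular point. Hence $|k|\le L/2$. ∎

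### Replacing the flow by an Anosov flow

We recall the derived-from-Anosov construction [FW] in the form we need. Near a singular orbit, after a time change, the flow is generated by
$$\partial_t-\kappa x\,\partial_x+\kappa y\,\partial_y$$
on the mapping torus of a symmetry $\sigma$ of a flat cone of angle $n\pi$. Here $(x,y)=(r\cos\vartheta,r\sin\vartheta)$, and $\sigma$ is a rotation or reflection preserving the two foliations. Call $(n,\sigma)$ the *type* of the orbit.

In the normal bundle of the flow, choose norms that are infinitesimally contracted on the stable line and expanded on the quotient by that line. We may take them to be $|dx|$ and $|dy|$ near singular orbits. For this, interpolate their logarithms with a cutoff varying slowly in $\log r$. Rescale so that this holds for $r\le3$.

Replace $-\kappa x$ by $a(r)x$, where $a$ is nonincreasing, $a(1)=0$, $a'(1)<0$, and $a=-\kappa$ for $r\ge2$. Remove the tubes $r<1/2$. The new flow enters the remaining manifold $N$ along its whole boundary. It preserves the old stable foliation and its transverse expansion.

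In each tube, a point of the maximal invariant set has $r>1$, or has $r=1$ and $y=0$. At all such points
$$\partial_x(a(r)x)=a+a'x^2/r<0.$$
By compactness, the stable line is uniformly contracted on this set. So the set is a hyperbolic attractor. Denote this flow on $N$ by $N^a$. Exchanging the roles of stable and unstable gives a repelling flow $N^r$.

Their foliations meet the boundary in the kernels of
$$\cos\vartheta\,d\vartheta-\kappa\sin\vartheta\,dt
\qquad\text{and}\qquad
\sin\vartheta\,d\vartheta-\kappa\cos\vartheta\,dt.$$
Glue an attracting and a repelling boundary of the same type by $(\vartheta,t)\mapsto(-\vartheta,-t)$ if $\sigma$ is a rotation, and by $(\vartheta,t)\mapsto(\vartheta,-t)$ if it is a reflection. The foliations become transverse, even if the two values of $\kappa$ differ. A closed flow assembled in this way is Anosov [FW; BBY, Proposition 1.1].

To record the meridians of $N$, we insert hyperbolic pieces. For each type $(n,\sigma)$, fix a pseudo-Anosov surface homeomorphism with four fixed singular points, one of that type. To obtain one, take an $n$-fold cyclic cover of the pillowcase totally branched over its four corners. Lift the map $\left(\begin{smallmatrix}1&2\\2&3\end{smallmatrix}\right)$ or its square, and compose with a deck transformation.

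The exterior $Y$ of the singular orbits of its suspension is hyperbolic, by Thurston's theorem. Glue $Y^r$ to $Y^a$ along the other three boundary components. Insert a copy of this block between $N^a$ and $N^r$ at each singular orbit of type $(n,\sigma)$. We obtain an Anosov flow $\Phi$ on a closed manifold $W(\phi)$.

**Lemma 7.3.** *As $\phi$ varies on $M$, a component $W^o$ of the orientation cover of $W(\phi)$ takes finitely many homeomorphism types.*

*Proof.* Cut $W^o$ along the lifts of $\partial N^a\cup\partial N^r$. By Lemma 7.1, the lifts of the inserted blocks come from a finite list and are bounded in number. Every other part is covered by $N_1$, with a degree $e$ depending only on $M$. Compose these coverings with the map from Lemma 7.2, choosing orientations to get degree $+e$.

Each cutting torus $T$ now receives two maps of degree $e$. One comes from boundary tori of a copy of $X$. The other consists of $e$ copies of the identity. They are bordant over $T$, since $\Omega_2(T)=H_2(T)$. By Lemma 7.2, there are finitely many such maps up to homotopy, in the coordinates supplied by the inserted blocks. So the bordisms can be chosen from a finite list.

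Glue together the copies of $X$, these bordisms, and $e$ copies of each lifted block. Take a connected sum if necessary. This gives a closed oriented manifold from a finite list with a degree $e$ map to $W^o$. Apply Liu's theorem. ∎

### Proof of Theorems A and B

By Lemma 7.3 and Theorem 6.2, the pairs $(\pi_1W(\phi),\mathcal P(\Phi))$ form finitely many isomorphism classes. The manifolds $W(\phi)$ are Haken and $P^2$-irreducible, so these isomorphisms are induced by homeomorphisms. It remains to recover $(\pi_1M,\mathcal P(\phi))$, up to finitely many choices, from $(W(\phi),\mathcal P(\Phi))$.

The submanifold $N^a$ is a union of pieces of the geometric decomposition, so there are finitely many choices for it. By Mostow rigidity, there are finitely many ways to identify the adjacent hyperbolic pieces with the fixed manifolds $Y$. These identifications determine the meridians, and hence the quotient map
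$$\pi:\pi_1N\to\pi_1M.$$

We claim that $\mathcal P(\phi)$ consists exactly of the elements having a nontrivial power in $\pi\big(\mathcal P(\Phi)\cap\pi_1N\big)$.

Every closed orbit of $\Phi$ lies in one attracting or repelling part. So an element of $\mathcal P(\Phi)\cap\pi_1N$ is peripheral in $N$, or is represented by a loop in a stable leaf of $\phi$. In both cases its image under $\pi$ is trivial or periodic.

Conversely, a power of any closed orbit of $\phi$ can be pushed into $N$ within its stable leaf. It then lies in a stable leaf of $\Phi$, so it is periodic for $\Phi$. This proves the claim, and with it Theorem B. Theorem A follows from [BFM]. ∎
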